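\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathbb A}
\newcommand{\B}{\mathbb B}
\newcommand{\F}{\mathbb F}
\newcommand{\T}{\mathbb T}
\newcommand{\X}{\mathbb X}
\newcommand{\Y}{\mathbb Y}
\newcommand{\ep}{\varepsilon}
\newcommand{\pd}{\partial}
\newcommand{\jx}{\langle x\rangle}
\newcommand{\dv}{\operatorname{div}}
\newtheorem{mainthm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{defn}[prop]{Definition}

\title[Inviscid limits of solitary traveling waves]{Inviscid and incompressible limits of solitary traveling waves for the free boundary compressible Navier-Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
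We prove that every smooth irrotational solitary gravity water wave is a limit of traveling waves in a viscous compressible liquid. The liquid occupies a two-dimensional layer of finite depth, adheres to a flat bed, and is driven by a pressure that moves along its free surface. Starting from a solitary wave of any amplitude, we construct traveling wave solutions of the free boundary compressible Navier-Stokes equations for all small viscosities $\nu>0$ and all small Mach numbers $M\ge0$, with no relation imposed between the two. The driving pressure is supported in an arbitrary interval and vanishes as $(\nu,M)\to0$.

Up to a uniformly small error, each solution consists of an inviscid wave and a nonlinear Prandtl layer that runs along the entire bed. The drag is asymptotic to a multiple of $\sqrt\nu$ that is determined by this layer. For nondegenerate waves we find the threshold amplitude above which a pressure of given profile sustains the wave. The proof uses streamline coordinates, in which the continuity equation causes no derivative loss, and rests on a linear estimate that loses only powers of $\log(1/\nu)$.
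\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The solitary wave is one of the oldest objects in the theory of water waves. As a solution of the incompressible Euler equations it is well understood, from long waves of small amplitude up to the highest wave. A real liquid, however, is viscous and slightly compressible, and it sticks to the bed. In such a liquid a wave of permanent form has to be supplied with power. The rigorous theory of these driven waves was begun by Leoni and Tice~\cite{LT} and extended to compressible liquids by Stevenson and Tice~\cite{ST}; it produces small solutions at a fixed viscosity. The introduction of~\cite{ST} proposes inviscid and incompressible limits as a way to connect that theory with the classical one.

In this paper we make the connection for two-dimensional solitary gravity waves. The inviscid limit is singular, since the no-slip condition creates a boundary layer with a velocity jump of order one. We must therefore justify Prandtl's expansion on a whole line, beneath a free surface, and for an outer flow that is far from a shear flow.

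Section~\ref{s:eq} states the equations, and Section~\ref{s:sol} recalls the solitary waves and explains why a pressure must be applied. We review the literature in Section~\ref{s:prev} and pass to streamline coordinates in Section~\ref{s:stream}. The results are stated in Section~\ref{s:main}, the proof is outlined in Section~\ref{s:strat}, and notation is collected in Section~\ref{s:not}.

\subsection{The traveling wave equations and stratified equilibria}\label{s:eq}

We consider a layer of barotropic liquid without surface tension, and a wave that moves through it to the left. We choose units in which the wave speed, the density at atmospheric pressure, and the mass of the resting layer per unit length all equal one. In the frame of the wave the liquid occupies $\Omega[\eta]=\{0<y<b+\eta(x)\}$, with free surface $\Sigma[\eta]$, outward unit normal $n$, and bed $\Sigma_0=\{y=0\}$. The density $\varrho$, velocity $u$, and gauge pressure $p$ satisfy
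\begin{equation}\label{NS}
\begin{cases}
\dv(\varrho u)=0,\quad 1/\varrho=\Upsilon(M^2p)&\text{in }\Omega[\eta],\\
\varrho\, u\cdot\nabla u+\nabla p-\nu\dv\mathbb Su=-g\varrho e_2&\text{in }\Omega[\eta],\\
u\cdot n=0,\quad (pI-\nu\,\mathbb Su)n=Pn&\text{on }\Sigma[\eta],\\
u=e_1&\text{on }\Sigma_0,
\end{cases}
\end{equation}
where $\mathbb Su=\nabla u+\nabla u^{\mathrm t}+(\lambda-1)(\dv u)I$. Here $1/\nu$ is the Reynolds number, $1/\sqrt g$ is the Froude number, $\lambda>0$ is the ratio of bulk to shear viscosity, and $P=P(x)$ is the applied pressure. The equation of state $\Upsilon$ is real analytic near $0$, with $\Upsilon(0)=1$ and $\Upsilon'(0)=-1$. Thus $M\ge0$ is the Mach number, and $M=0$ gives the incompressible equations. Polytropic and Tait laws are of this form. We fix $\lambda$, $\Upsilon$, and $g\in(0,1)$ throughout.

When $P=0$ there is a stratified equilibrium with $u=e_1$ and $\eta=0$. In terms of the mass $s\in[0,1]$ lying below a given level, its pressure and height are
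\[
p_\infty(s)=g(1-s),\qquad h_\infty(s)=\int_0^s\Upsilon(M^2p_\infty(s'))\,ds',
\]
and $b=h_\infty(1)$. We seek solutions that approach this equilibrium as $|x|\to\infty$.

\subsection{Solitary waves and the role of the applied pressure}\label{s:sol}

By a \emph{solitary wave} we mean a pair $(\eta_0,\psi_0)$ of smooth functions with bounded derivatives such that $\eta_0\not\equiv0$, $\eta_0>-1$, and
\begin{equation}\label{solitary}
\begin{cases}
\Delta\psi_0=0&\text{in }\{0<y<1+\eta_0\},\\
\psi_0=1,\quad \frac12|\nabla\psi_0|^2+g\eta_0=\frac12&\text{on }\{y=1+\eta_0\},\\
\psi_0=0&\text{on }\{y=0\},
\end{cases}
\end{equation}
with $\eta_0\to0$ and $\nabla\psi_0\to e_2$ uniformly as $|x|\to\infty$. The restriction $g<1$ costs nothing, because every solitary wave is supercritical~\cite{KLW}.

Solutions of~\eqref{NS} obey the balance
\begin{equation}\label{drag}
\mathcal D:=\nu\int_{\Omega[\eta]}\mathbb Su:\nabla u=-\int_\R P\eta'\,dx,
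\end{equation}
which we verify in Section~\ref{s:stream}. The right side is the horizontal force that $P$ exerts on the wave, so we call $\mathcal D$ the \emph{drag}. It follows that only the equilibrium exists when $P=0$. The question is whether a solitary wave can be sustained by a pressure that disappears together with $\nu$ and $M$.

\subsection{Previous work}\label{s:prev}

Small solitary waves were constructed by Friedrichs and Hyers~\cite{FH} and by Beale~\cite{Be}, and large ones by Amick and Toland~\cite{AT}. For their symmetry and decay see Craig and Sternberg~\cite{CS}, and for their analytic continuation see Chen, Walsh, and Wheeler~\cite{CWW}. Ramadan and Walsh~\cite{RW} recently constructed compressible inviscid water waves, including solitary waves, by continuation in the Mach number.

The viscous solitary waves of~\cite{LT,ST}, and those of Choi and Tice~\cite{CT} for a heat conducting fluid, come from implicit function theorems at the equilibrium with the viscosity held fixed. Banihashemi and Nguyen~\cite{BN} found large periodic waves driven by a surface stress. On an incline, Stevenson and Tice~\cite{STb} constructed bores, and Abraham and Wheeler~\cite{AW} constructed global branches of roll waves. For traveling waves, the vanishing viscosity limit was established in~\cite{STs} for a shallow water model that retains a frictional damping term. For the time-dependent free surface problem without a bed, it was proved on short time intervals by Masmoudi and Rousset~\cite{MR}. The dissipation in the layer beneath a small solitary wave was computed formally by Keulegan~\cite{Ke}.

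For the steady Prandtl equations we refer to Oleinik and Samokhin~\cite{OS}. The justifications of the steady expansion that are closest to ours concern an incompressible fluid above a moving plate, with no free surface. Guo and Nguyen~\cite{GN} treated shear flows on short intervals. Iyer treated a uniform flow on a half line when the velocity jump is small~\cite{I1}, and outer flows close to shear flows~\cite{I2}. For a plate at rest see G\'erard-Varet and Maekawa~\cite{GM}, Guo and Iyer~\cite{GI}, and Iyer and Masmoudi~\cite{IM}. Gao and Zhang~\cite{GZ1,GZ2} handled long intervals for shear flows and short intervals for general outer flows, and Fei, Gao, Lin, and Tao~\cite{FGLT} handled closed streamlines. We know of no earlier construction of Navier-Stokes traveling waves, compressible or incompressible, that converge to a solitary water wave.

\subsection{Streamline reformulation}\label{s:stream}

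We use the coordinates of von Mises and Dubreil-Jacotin~\cite{DJ}. Write $\varrho u=(\psi_y,-\psi_x)$, with $\psi=0$ on the bed and $\psi=1$ on the surface. If $u_1>0$, then the streamline $\{\psi=s\}$ is a graph $y=h(x,s)$, and all unknowns become functions on the strip $S=\R\times(0,1)$. With $\tau=1/u_1$, the first line of~\eqref{NS} and the kinematic condition reduce to
\[
u=(1,h_x)/\tau,\qquad h_s=\tau\,\Upsilon(M^2p).
\]
We write $V=(h_x,\tau)$. The conditions on the bed are $h=0$ and $\tau=1$.

Let $H(p)=\int_0^p\Upsilon(M^2p')\,dp'$ be the enthalpy, and let $B=\frac12|u|^2+gh+H(p)$. At the equilibrium $B$ equals a constant $B_\infty$. Given $z=(\theta,\Theta)$ vanishing at $s=0$, we test the momentum equation with $\zeta=\Theta u-\theta e_2$. Since $\varrho\,dx\,dy=\tau\,dx\,ds$ and $u\cdot\nabla=\tau^{-1}\pd_x$, the inviscid terms give $\iint_S B_x\Theta-(\pd_xu_2+p_s+g\tau)\theta$. We integrate by parts and use the dynamic boundary condition. System~\eqref{NS} then takes the form
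\begin{equation}\label{weak}
\mathcal F(h,\tau,p)=(\mathcal IP,0),\qquad \mathcal IP[z]=\int_\R P\,\theta(x,1)\,dx=\iint_SP\theta_s,
\end{equation}
where $\mathcal F=(\mathcal F^1,\mathcal F^2)$, $\mathcal F^2=h_s-\tau\Upsilon(M^2p)$, and
\begin{equation}\label{F1}
\mathcal F^1[z]=\iint_S u_2\theta_x+(p-p_\infty)\theta_s-g(\tau-1)\theta-(B-B_\infty)\Theta_x+\nu\,\mathsf C(\nabla u,\nabla\zeta).
\end{equation}
From here on $\nabla=(\pd_x,\pd_s)$. We have written $\mathsf C(\nabla u,\nabla\zeta)=h_s\,\mathbb Su:D\zeta$, where $D=(\pd_x-h_xh_s^{-1}\pd_s,\,h_s^{-1}\pd_s)$ is the Eulerian gradient. The bilinear form $\mathsf C$ is symmetric and nonnegative, and its coefficients are rational in $(h_x,h_s)$. We abbreviate $(\mathcal IP,0)$ to $\mathcal IP$.

A \emph{strong solution} is a solution of~\eqref{weak} satisfying the conditions on the bed, with $h-h_\infty$ and $V-(0,1)$ in $H^2(S)$, $p-p_\infty\in H^1(S)$, $h_x$ bounded, and $\tau$ and $h_s$ bounded above and away from zero. Reversing the computation shows that it solves~\eqref{NS} almost everywhere, with the boundary conditions holding in the sense of traces. The choice $z=-(h_x,\tau-1)$ gives $\zeta=u-e_1$. For this choice the inviscid part of~\eqref{F1} is minus the integral of
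\[
\pd_x\Big(\frac{1+h_x^2}{2\tau}-gh\tau+ph_s-\tau H(p)+B_\infty\tau\Big),
\]
and so it vanishes. This proves~\eqref{drag}.

An \emph{inviscid flow} is a solution of~\eqref{weak} with $\nu=0$ and $B\equiv B_\infty$, in which only $h=0$ is required on the bed. Such flows are irrotational. Set $W(V)=(1+h_x^2)/(2\tau)+\tau/2$. The Hessian $D^2W$ is positive definite, $DW(0,1)=0$, and $D^2W(0,1)=I$. When $M=0$ we have $V=\nabla h$, and an inviscid flow $h_0$ with applied pressure $P_0$ solves
\begin{equation}\label{euler}
\iint_SDW(\nabla h_0)\cdot\nabla\theta-g\int_\R(h_0-1)\theta\big|_{s=1}=\int_\R P_0\,\theta\big|_{s=1}.
\end{equation}
For $P_0=0$ this is~\eqref{solitary}. Its linearization is the form
\[
Q_0[\phi,\theta]=\iint_SD^2W(\nabla h_0)\nabla\phi\cdot\nabla\theta-g\int_\R\phi\,\theta\big|_{s=1}
\]
on ${}_0H^1=\{\phi\in H^1(S):\phi|_{s=0}=0\}$, whose kernel we denote by $\mathcal K$. For a solitary wave $\pd_xh_0\in\mathcal K$, and we call the wave \emph{nondegenerate} if $\pd_xh_0$ spans $\mathcal K$.

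Finally, consider an inviscid flow at Mach number $M$, and let $U_M(x)$ and $r_M(x)$ be its velocity and density on the bed. Its \emph{Prandtl layer} is the function $q_M(x,Y)=(U_M^2+\sigma)^{1/2}$ determined by
\begin{equation}\label{prandtl}
\sigma_x=r_Mq_M\sigma_{YY}\ \text{ in }\R\times(0,\infty),\qquad \sigma(x,0)=1-U_M^2,\qquad \sigma\to0\text{ as }x\to-\infty.
\end{equation}
We define
\[
D_M=\int_\R\int_0^\infty r_Mq_M(\pd_Yq_M)^2\,dY\,dx.
\]

\subsection{Statement of main results}\label{s:main}

We write $\ell=\log(1/\nu)$. All unknowns are viewed as functions on $S$.

\begin{mainthm}[Proved in Section~\ref{s:pde}]\label{T1}
Let $h_0$ be any solitary wave, and let $I\subset\R$ be a nonempty bounded open interval. There exist $\nu_0,M_0>0$ such that the following hold for $0<\nu\le\nu_0$ and $0\le M\le M_0$, with implicit constants independent of $\nu$ and $M$.
\begin{enumerate}
\item Inviscid waves: There is an inviscid flow $h_M$, with velocity $u_M$, density $\varrho_M$, and applied pressure $P_M\in C_c^\infty(I)$, such that $\|h_M-h_0\|_{C^{10}}+\|P_M\|_{C^j}\lesssim_jM^2$ for every $j$.
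\item Existence: There is a strong solution of~\eqref{NS} whose applied pressure $P\in C_c^\infty(I)$ satisfies $\|P-P_M\|_{C^j}\lesssim_j\sqrt\nu\,\ell^2$ for every $j$.
\item Prandtl expansion: We have $\|h-h_M\|_{L^\infty}\lesssim\sqrt\nu\,\ell^3$ and
\[
\big\|u-u_M-\big(q_M(x,s/\sqrt\nu)-U_M(x)\big)e_1\big\|_{L^\infty}+\|\varrho-\varrho_M\|_{L^\infty}\lesssim\nu^{1/4}\ell^3.
\]
\item Drag law: $\mathcal D=\sqrt\nu\,D_M+O(\nu^{3/4}\ell^3)$, and $D_M\to D_0>0$ as $M\to0$.
\item Nondegenerate waves: If $h_0$ is nondegenerate, then $P_M=0$ and $\|P\|_{C^j}\asymp_j\sqrt\nu$.
\end{enumerate}
\end{mainthm}

In particular, the free surface satisfies $\|\eta-\eta_0\|_{L^\infty}\lesssim M^2+\sqrt\nu\,\ell^3$. The theorem contains the inviscid limit at a fixed Mach number, the inviscid limit for incompressible flow, and the joint limit along any path.

Theorem~\ref{T1} is allowed to choose the pressure. In an experiment one prescribes its profile and amplitude, and the position of the wave is unknown. For a nonzero $\Pi\in C_c^\infty(\R)$ we set
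\[
\Gamma(a)=-\int_\R\Pi(x-a)\eta_0'(x)\,dx,\qquad\kappa_*=D_0/\max\Gamma.
\]
We will see that $\max\Gamma>0$.

\begin{mainthm}[Proved in Section~\ref{s:pde}]\label{T2}
Let $h_0$ be a nondegenerate solitary wave, and let $\kappa>0$.
\begin{enumerate}
\item Locking above the threshold: Suppose $\kappa>\kappa_*$. For all sufficiently small $\nu$ and $M$ there are shifts $a_-<a_+$ such that~\eqref{NS} with $P=\kappa\sqrt\nu\,\Pi(\cdot-a_\pm)$ has a strong solution obeying the third and fourth items of Theorem~\ref{T1}. Moreover, $\kappa\Gamma(a_\pm)\to D_0$ as $(\nu,M)\to0$.
\item Nonuniqueness: In the same situation, the single pressure $\kappa\sqrt\nu\,\Pi$ drives at least three distinct traveling waves. Two are close to translates of the solitary wave, and one is close to the equilibrium.
\item Sharpness: Suppose $\kappa<\kappa_*$. There is no sequence of strong solutions with $(\nu_n,M_n)\to0$ and $P=\kappa\sqrt{\nu_n}\,\Pi(\cdot-a_n)$ for which $\varrho_n\to1$ and $u_n-u_0-(q_0(x,s/\sqrt{\nu_n})-U_0)e_1\to0$ uniformly.
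\end{enumerate}
\end{mainthm}

The method also takes the limits in the small data setting of~\cite{LT,ST}, for a pressure that does not shrink with the viscosity.

\begin{mainthm}[Proved in Section~\ref{s:pde}]\label{T3}
There is a $\delta_0>0$, depending only on $g$, with the following property. Let $P\in C_c^\infty(\R)$ satisfy $\|P\|_{H^2}\le\delta_0$. For all sufficiently small $\nu$ and $M$, there are an inviscid flow $h_M$ and a strong solution of~\eqref{NS}, both with applied pressure $P$, that obey the third item of Theorem~\ref{T1}.
\end{mainthm}

We make two remarks. First, Theorem~\ref{T1} needs no spectral hypothesis. This matters because the solitary wave branch contains bifurcation points~\cite{Pl}. Small solitary waves are nondegenerate. Indeed, the linearization is invertible on even functions (see~\cite{CWW} and~\cite[Theorem 7.1]{HW}), and its odd kernel is spanned by $\pd_xh_0$ because this solution has a sign on $\{x>0\}$.

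Second, the results have limits. They are two-dimensional, they omit surface tension, and they do not cover the highest wave, which has a corner. The threshold $M_0$ depends on the wave, and we make no claim about dynamic stability.

\subsection{Summary of strategy and layout of paper}\label{s:strat}

\textbf{Main difficulties.} The boundary layer is of order one, and it leaves a wake that decays algebraically until it fills the channel at $x\sim1/\nu$. The inviscid linearization has a kernel and no sign. Finally, the continuity equation is hyperbolic, which in~\cite{ST} causes a derivative loss and calls for a Nash-Moser theorem. In streamline coordinates the transport operator is always $\pd_x$, and the contraction principle will suffice.

\textbf{Nonlinear analysis.} Section~\ref{s:inv} constructs the inviscid flows and their Prandtl layers. In Section~\ref{s:nl} we choose norms that count one $x$-derivative as two $s$-derivatives at the scale $\sqrt\nu$. In these norms the sum of the inviscid flow and its layer solves the equations up to $O(\nu^{1/2})$, while each product costs a factor $\nu^{-1/4}\ell$. No higher terms of the boundary layer expansion are needed.

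\textbf{Linear analysis.} Section~\ref{s:lin} inverts the linearization with a loss of $\ell^2$. The inviscid part of~\eqref{F1} is the first variation of an action, evaluated on $(\theta,\Theta_x)$. A decreasing weight in $x$, in the spirit of Kato's local smoothing estimate~\cite{Ka}, therefore gives a coercive inequality modulo a local norm of the streamline displacement. The boundary layer is invisible in that norm, so compactness reduces the estimate to the invertibility of $Q_0$. We remove the kernel of $Q_0$ by leaving finitely many components of the pressure free. We gain half an $x$-derivative with a version of Kaplan's Hilbert transform multiplier~\cite{Kp}, and we gain normal derivatives by the method of Matsumura and Nishida~\cite{MN}.

\textbf{Conclusion and appendices.} Section~\ref{s:con} carries out the contraction and uses~\eqref{drag} to determine the pressure. The appendices contain product estimates and two standard PDE tools.

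\subsection{Conventions of notation}\label{s:not}

We always assume that $\nu$ and $M$ are small, and we write
\[
\ep=\sqrt\nu,\qquad \mu=\nu^{-1/4}\ell,\qquad \alpha=\jx^{-3/4},\qquad\beta=\jx^{-7/8},\qquad\jx=(1+x^2)^{1/2}.
\]
Implicit constants never depend on $\nu$ or $M$. The norm of $L^2(S)$ is $\|\cdot\|$. The functions $|f|_2(x)$ and $|f|_\infty(x)$ are the norms of $f(x,\cdot)$ in $L^2(0,1)$ and $L^\infty(0,1)$, and $L^pL^q=L^p_x(\R;L^q_s(0,1))$. We set $S_R=(-R,R)\times(0,1)$. Fourier transforms and multipliers act in $x$ only. For $f$ vanishing at $s=0$ we use the inequalities $|f|_2\le|f_s|_2$ and $|f/s|_2\le2|f_s|_2$ without comment.

\section{Inviscid flows and their boundary layers}\label{s:inv}

\subsection{Incompressible flows}

The following class contains the base flows of all three theorems.

\begin{defn}[Admissible flows]
A smooth solution $h_0$ of~\eqref{euler}, with $P_0\in C_c^\infty(\R)$ and $h_0(\cdot,0)=0$, is admissible if all its derivatives are bounded, $\inf\pd_sh_0>0$, $\nabla h_0\to e_2$ uniformly as $|x|\to\infty$, and $\operatorname{osc}U_0^2:=\sup U_0^2-\inf U_0^2<1$.
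\end{defn}

\begin{lem}[Solitary waves are admissible]\label{l:adm}
Every solitary wave defines an admissible flow, and $U_0\not\equiv1$.
\end{lem}
\begin{proof}
The harmonic function $\pd_y\psi_0$ is positive on the boundary by Hopf's lemma, and it tends to $1$ at infinity. Hence $\inf\pd_y\psi_0>0$, and $h_0$ is well defined.

Suppose that $1+\eta_0$ has a minimum value $a<1$. Then $\psi_0-y/a\le0$ with equality at the trough, so $\pd_y\psi_0\ge1/a$ there. But~\eqref{solitary} gives $|\nabla\psi_0|^2=1+2g(1-a)<3-2a\le a^{-2}$ at that point, a contradiction. Thus $\eta_0\ge0$, so $\psi_0\le y$ and $0<\inf U_0\le U_0\le1$. If $U_0\equiv1$, then $\psi_0-y$ has zero Cauchy data on the bed, which forces $\eta_0\equiv0$.
\end{proof}

Supercriticality enters through the next lemma.

\begin{lem}[Coercivity and decay]\label{l:coer}
Let $A$ be a bounded, symmetric, uniformly positive definite matrix field on $S$, with $A\to I$ uniformly as $|x|\to\infty$. Let $Q$ be the form $Q_0$ with $A$ in place of $D^2W(\nabla h_0)$.
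\begin{enumerate}
\item There are $c,C,R_0>0$, depending only on $g$, the bounds on $A$, and its rate of convergence, such that for $f\in H^1(0,1)$ with $f(0)=0$, $f_1\in L^2(0,1)$, and $\mathbf f=(f_1,f')$,
\[
\int_0^1A(x,s)\mathbf f\cdot\mathbf f\,ds-gf(1)^2\ge c|\mathbf f|_2^2-C\mathbf 1_{\{|x|\le R_0\}}|f|_2^2.
\]
\item Suppose that $\phi|_{s=0}=0$, that $\|\nabla\phi\|_{L^2(S_R)}$ grows at most polynomially in $R$, and that $Q[\phi,\theta]=0$ for all compactly supported $\theta\in{}_0H^1$ vanishing on some fixed $S_R$. Then $e^{\delta|x|}\nabla\phi\in L^2$ for some $\delta>0$.
\end{enumerate}
\end{lem}
\begin{proof}
For large $|x|$ the first item follows from $f(1)^2\le|f'|_2^2$ and $g<1$. For the remaining $x$ use $f(1)^2\le2|f|_2|f'|_2$.

For the second item we use Agmon's argument. We may assume $R\ge R_0$. Let $\chi(x)$ be a cutoff that vanishes for $|x|\le R$ and equals $1$ for $|x|\ge R+1$, and set $\chi_n=\chi\exp(\delta\min\{|x|,2n-|x|\})$. By approximation we may take $\theta=\chi_n^2\phi$. This gives
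\[
0=Q[\chi_n\phi,\chi_n\phi]-\iint A_{11}(\chi_n')^2\phi^2\ge(c-C\delta^2)\|\nabla(\chi_n\phi)\|^2-C,
\]
with $C$ independent of $n$. Take $\delta$ small and let $n\to\infty$.
\end{proof}

For the rest of the paper $h_0$ is a fixed admissible flow. The function $h_0-s$ satisfies the hypotheses of the second item with $A=\int_0^1D^2W(e_2+r(\nabla h_0-e_2))\,dr$. Interpolating with the bounds on its derivatives, we see that $h_0-s$ and all its derivatives decay at a common exponential rate.

By the first item, $Q_0$ is a compact perturbation of a coercive form. It is therefore Fredholm of index zero, and $d=\dim\mathcal K$ is finite. For $\Pi=(\Pi_1,\dots,\Pi_d)$ in $C_c^\infty(\R)^d$ we set $\mathcal N_\Pi\phi=\int_\R\Pi(x)\phi(x,1)\,dx\in\R^d$. We call $\Pi$ \emph{complementary} if $\mathcal N_\Pi$ is injective on $\mathcal K$.

\begin{lem}[Complementary pressures]\label{l:comp}
Every nonempty open interval $I$ contains the support of a complementary $\Pi$. If $\Pi$ is complementary and $(\phi,c)\in{}_0H^1\times\R^d$ satisfies $\mathcal N_\Pi\phi=0$ and $Q_0[\phi,\theta]=c\cdot\mathcal N_\Pi\theta$ for all $\theta\in{}_0H^1$, then $(\phi,c)=0$.
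\end{lem}
\begin{proof}
If $\phi\in\mathcal K$ vanishes on $I\times\{1\}$, then so does its conormal derivative, by the natural boundary condition. Unique continuation gives $\phi=0$. Hence the functionals $\phi\mapsto\int\Pi_1\phi(\cdot,1)$ with $\Pi_1\in C_c^\infty(I)$ span the dual of $\mathcal K$, which proves the first claim. For the second, taking $\theta\in\mathcal K$ gives $c=0$. Then $\phi\in\mathcal K$, and so $\phi=0$.
\end{proof}

\subsection{Compressible flows}

Lightly compressible solitary waves were constructed in~\cite{RW}. We need a version that allows an arbitrary kernel.

\begin{prop}[Inviscid flows at small Mach number]\label{p:euler}
Let $\Pi^0$ be complementary. There is a $\delta>0$ such that for all small $M$ there is an inviscid flow $(h_M,\tau_M,p_M)$, with applied pressure $P_M=P_0+c_M\cdot\Pi^0$, satisfying
\[
\big\|e^{\delta\jx}\big((h_M-h_\infty)-(h_0-s)\big)\big\|_{H^{20}}+|c_M|\lesssim M^2.
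\]
If $h_0$ is a nondegenerate solitary wave, then $P_M=0$.
\end{prop}
\begin{proof}
At $M=0$ the equations $B=B_\infty$ and $\mathcal F^2=0$ give $\tau=h_s$ and $p=B_\infty-gh-\frac12|u|^2$. By the implicit function theorem, they determine $(\tau,p)$ as an analytic function of $(h,\nabla h,M^2)$ for small $M$ and $(h,\nabla h)$ near the range of $(h_0,\nabla h_0)$. It remains to solve
\[
\pd_xu_2+p_s+g\tau=0\ \text{ in }S,\qquad p|_{s=1}=P_0+c\cdot\Pi^0,\qquad\mathcal N_{\Pi^0}\phi=0,
\]
for $c$ and $h=h_\infty+(h_0-s)+\phi$, where $\phi|_{s=0}=0$.

Because $h_\infty$ solves the unforced problem, these equations define a $C^1$ map of $(\phi,c,M^2)$ from $e^{-\delta\jx}H^{20}\times\R^d\times\R$ to $e^{-\delta\jx}(H^{18}\times H^{37/2})\times\R^d$. Its derivative in $(\phi,c)$ at the origin is the boundary value problem associated with $Q_0$, bordered by $\Pi^0$. For $\delta=0$ this is an isomorphism, by Lemma~\ref{l:comp}, the Fredholm property, and elliptic regularity. Conjugation by the weight is an $O(\delta)$ perturbation, so it is still an isomorphism for small $\delta$. The implicit function theorem now applies.

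In the nondegenerate case $d=1$, and~\eqref{drag} with $\nu=0$ gives $c_M\int\Pi^0\eta_M'=0$. The integral is close to $\mathcal N_{\Pi^0}\pd_xh_0\ne0$, so $c_M=0$.
\end{proof}

\subsection{The Prandtl layer}

\begin{prop}[Existence and decay of the layer]\label{p:prandtl}
For small $M$, problem~\eqref{prandtl} has a unique solution such that $q_M^2\ge1-\operatorname{osc}U_M^2>0$ and
\begin{equation}\label{decay}
|\pd_x^i\pd_Y^j\sigma|\lesssim\jx^{-7/8-i-j/2}\big(1+Y\jx^{-1/2}\big)^{-6}\qquad(0\le i\le5,\ 0\le j\le4).
\end{equation}
Moreover, $D_M\to D_0$ as $M\to0$, and $D_0>0$ unless $U_0\equiv1$.
\end{prop}
\begin{proof}
We drop the subscript $M$ and divide the proof into steps.

\textbf{Step 1}: Existence. We solve the equation on $(-n,n)\times(0,n)$, with zero data at $x=-n$ and at $Y=n$, and with the data at $Y=0$ cut off near $x=-n$. The maximum principle gives $1-\sup U^2\le\sigma\le1-\inf U^2$. Thus $q^2\ge1-\operatorname{osc}U^2$, and the coefficient $a=rq$ is bounded above and away from zero. Classical theory~\cite[Chapter V]{LSU} then provides a solution. Comparison gives $|\sigma|\le Ce^{\delta x-\delta'Y}$ for a small $\delta'>0$. The Krylov-Safonov and Schauder estimates~\cite{Li} let us send $n\to\infty$, and they give~\eqref{decay} for $x$ bounded above.

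\textbf{Step 2}: Decay downstream. Suppose that $a_-\le a\le a_+$ for $x\ge x_0\ge1$. For $\iota\in\{0,1\}$ and $\gamma,N>0$, set
\[
\bar\sigma=(Y+1)^\iota x^{-\gamma}\mathsf s^N,\qquad\mathsf s=\Big(1+\frac{(Y+1)^2}{4(N+1)a_+x}\Big)^{-1}\in(0,1).
\]
Differentiation shows that
\[
\frac{x(\bar\sigma_x-a\bar\sigma_{YY})}{\bar\sigma}\ge N(1-\mathsf s)^2+\frac{(2\iota+1)Na_-}{2(N+1)a_+}\,\mathsf s-\gamma.
\]
The right side is nonnegative if $\gamma<(\iota+\frac12)a_-/a_+$ and $N$ is large. A multiple of $\bar\sigma$ dominates $|\sigma|$ on $\{x=x_0\}$ and on $\{Y=0\}$, where $\sigma$ decays exponentially. It therefore dominates $|\sigma|$ for $x\ge x_0$.

The choice $\iota=0$, with $\gamma$ small, shows that $\sigma\to0$ uniformly as $x\to\infty$. Hence $a_-/a_+>11/12$ when $x_0$ is large, and we may take $\iota=1$ and $\gamma=11/8$. This proves~\eqref{decay} for $i=j=0$.

For the derivatives, rescale the box $\{|x'-x|<x/2,\ |Y'-Y|<\sqrt x\}$ to unit size. The rescaled $U$ and $r$ have bounded derivatives, and the rescaled boundary data are exponentially small. The Krylov-Safonov and Schauder estimates bound the derivatives of the rescaled coefficient $a$. The linear Schauder estimates then give~\eqref{decay}.

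\textbf{Step 3}: Uniqueness and continuity. The difference $f$ of two such solutions satisfies $f_x=af_{YY}+a'f$, where $\sup_Y|a'|$ is integrable in $x$ by~\eqref{decay}. Since $f\to0$ as $x\to-\infty$, the maximum principle gives $f=0$. The bounds~\eqref{decay} are uniform in $M$, so compactness, uniqueness, and dominated convergence give $D_M\to D_0$. If $D_0=0$, then $\sigma_Y\equiv0$, so $\sigma\equiv0$ and $U_0\equiv1$.
\end{proof}

\section{Nonlinear analysis}\label{s:nl}

\subsection{Banach spaces for the traveling wave problem}

For $f\in L^2(S)$ we define a truncated seminorm of order one half by
\[
[f]^2=\iint_{|x-x'|\ge\nu}\frac{|f(x,\cdot)-f(x',\cdot)|_2^2}{|x-x'|^2}\,dx\,dx'=\int_\R\mathsf k(\xi)|\hat f|_2^2\,d\xi.
\]
Here $\mathsf k(\xi)=4\int_\nu^\infty(1-\cos r\xi)r^{-2}dr\asymp\min\{|\xi|,1/\nu\}$. We write $\langle\cdot,\cdot\rangle$ for the associated bilinear form, and we set $\Lambda=\min\{|\xi|+\nu,1/\nu\}$. The basic norms are
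\begin{align*}
\|f\|_\A&=[f]+\ep\|f\|+\|\alpha f\|\asymp\|\Lambda^{1/2}f\|+\|\alpha f\|,\\
\|f\|_\B&=\|f\|_\A+\|f_x\|_\A+\ep\big(\|f_{xx}\|+\|f_s\|+[f_s]\big)+\nu\|f_{xs}\|,\\
\|f\|_\F&=\|f\|+\|f_x\|+\ep\|f_s\|.
\end{align*}
Lemmas~\ref{l:emb} and~\ref{l:prod} record their properties. The space $\T$ of test functions $z=(\theta,\Theta)$ is $({}_0H^1)^2$ with the norm
\[
\|z\|_\T=\|\Lambda^{-1/2}(z_x,\theta_s)\|+\ep\|\nabla z\|.
\]

We denote a perturbation of $(h,\tau,p)$ by $Z=(\phi,t,\pi)$, and we write $v=(\phi_x,t)$ for the corresponding perturbation of $V$. We always require $\phi$, $\phi_x$, and $t$ to lie in ${}_0H^1$. The spaces of weak and strong perturbations have the norms
\begin{align*}
\|Z\|_{\X^0}&=\|(v,\phi_s,\pi)\|_\A+\ep\|\nabla v\|+\ep\|M^2\pi_x\|,\\
\|Z\|_{\X^1}&=\|Z\|_{\X^0}+\|Z_x\|_{\X^0}+\nu\|v_{ss}\|+\|\pi_s+gt\|+\|(\phi_s,M^2\pi)\|_\B.
\end{align*}
Note that $\|v\|_\B+\|\ep\nabla v\|_\F\lesssim\|Z\|_{\X^1}$. The corresponding spaces of data $(F,G)$ have the norms
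\begin{align*}
\|(F,G)\|_{\Y^0}&=\|F\|_{\T^*}+\|G\|_\A+\ep\|G_x\|,\\
\|(F,G)\|_{\Y^1}&=\|F\|_{\T^*}+\|F_x\|_{\T^*}+\|F\|_{\mathrm{int}}+\|G\|_\B.
\end{align*}
Here $F_x[z]=-F[z_x]$, and $\|F\|_{\mathrm{int}}$ is the $L^2(S)$ norm of the distribution obtained by restricting $F$ to $C_c^\infty(S)^2$.

Finally, we need a class of coefficients. A function $\gamma$ on $S$ belongs to $\mathcal M$ if there is a $\gamma_\infty\in C^2([0,1])$ such that
\begin{equation}\label{classM}
|\pd_s^j(\gamma-\gamma_\infty)|\le C(s+\ep)^{-j}\beta,\qquad|\pd_x^i\pd_s^j\gamma|\le C(s+\ep)^{-j}\beta^2\qquad(1\le i\le3,\ 0\le j\le2).
\end{equation}
Its norm is the best constant $C$ plus $\|\gamma_\infty\|_{C^2}$. Smooth functions of elements of $\mathcal M$ belong to $\mathcal M$.

\begin{lem}[Atomic data]\label{l:atoms}
The following functionals $F$ satisfy the stated bounds for $\|(F,0)\|_{\Y^1}$.
\begin{enumerate}
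\item $F=\mathcal IP$, with bound $C\|P\|_{H^2}$.
\item $F[z]=\iint f\cdot z_x$, with bound $C(\|f\|_\A+\|f_x\|_\A)$.
\item $F[z]=\ep\iint f:\nabla z$, with bound $C\|f\|_\F$.
\item $F[z]=\iint f_1f_2\Theta$, with bound $C\mu\|f_1\|_\F\|f_2\|_\F$.
\end{enumerate}
\end{lem}
\begin{proof}
By duality,
\begin{equation}\label{dual}
\Big|\iint f\cdot(z_x,\theta_s)\Big|\lesssim\|f\|_\A\|z\|_\T.
\end{equation}
This and the first item of Lemma~\ref{l:emb} give the first two bounds, and the third is immediate. For the last, $\|f_1f_2\|\le\|f_1\|_{L^\infty L^2}\|f_2\|_{L^2L^\infty}$ controls the interior norm. Both $f_1f_2$ and $(f_1f_2)_x$ are bounded in $L^1L^1\cap L^2L^1$ by $C\|f_1\|_\F\|f_2\|_\F$, and we pair them with $\Theta$ using the last item of Lemma~\ref{l:emb}.
\end{proof}

\subsection{The approximate solution}

We abbreviate $U=U_M$, $r=r_M$, and $q=q_M$. We evaluate $q$, $\sigma$, and $k=1/q-1/U$ at $Y=s/\ep$. Define
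\begin{equation}\label{approx}
\tau^a=\tau_M+k,\qquad p^a=p_M+g\int_s^1k\,ds',\qquad h^a=\int_0^s\tau^a\,\Upsilon(M^2p^a)\,ds'.
\end{equation}
This triple satisfies $\mathcal F^2=0$ and both conditions on the bed.

\begin{prop}[Properties of the approximate solution]\label{p:approx}
The following hold.
\begin{enumerate}
\item We have $\tau^a\asymp h^a_s\asymp1$. The functions $h^a_x$, $\tau^a$, $h^a_s$, and $p^a$ are bounded in $\mathcal M$, and $V^a_\infty=(0,1)$.
\item For each $s_0>0$, $V^a\to\nabla h_0$ uniformly on $\{s\ge s_0\}$ as $(\nu,M)\to0$.
\item $\|\mathcal F(h^a,\tau^a,p^a)-\mathcal IP_M\|_{\Y^1}\lesssim\ep$.
\end{enumerate}
\end{prop}
\begin{proof}
The function $k$ obeys the bounds~\eqref{decay}. In particular $(s+\ep)^j|\pd_x^i\pd_s^jk|\lesssim\jx^{-i}\beta$, which gives the bounds in $\mathcal M$. Also $s|k|\lesssim\ep\jx^{-3/8}$, which gives the second item. For small $s$ we have $\tau^a=1/q+O(s)$, and for the other values of $s$ we have $\tau^a=\tau_M+O(\ep)$. This proves the first item. We prove the third in two steps.

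\textbf{Step 1}: Inviscid terms. We write $f\in\mathcal O$ if
\[
|f|\lesssim\min\{\ep\jx^{-3/8},\beta\},\qquad|f_x|+|f_{xx}|\lesssim\ep\jx^{-11/8}.
\]
Such functions satisfy $\|f\|_\A+\|f_x\|_\A\lesssim\ep$. Indeed, in $[f]^2$ we may restrict to $|x'|\ge|x|$ by symmetry, and the integral in $x'$ is then $O(\ep^2\jx^{-7/4})$. The other terms are bounded directly.

By~\eqref{decay}, the class $\mathcal O$ contains $sk$, $p^a-p_M$, $h^a-h_M$, and $h^a_x-\pd_xh_M$. Moreover, $V_M(x,s)-(0,1/U)$ and its $x$-derivatives are $O(se^{-\delta|x|})$. It follows that $u_2^a-u_{M,2}$ and $B^a-B_\infty-\frac12\sigma$ belong to $\mathcal O$. The choice of $p^a$ gives $\iint(p^a-p_M)\theta_s-gk\theta=0$. We subtract the equation of the inviscid flow and apply Lemma~\ref{l:atoms}. Up to an error $O(\ep)$ in $\Y^1$, the inviscid part of the residual is $\frac12\iint\sigma_x\Theta$.

\textbf{Step 2}: Viscous terms. Let $\mathcal E$ stand for any function with $|\mathcal E|+|\mathcal E_x|+\ep|\mathcal E_s|\lesssim\beta$. We have $h^a_x=O(s)$, $u_1^a=q+O(s)$, and $1/h^a_s=rq+O(s+\ep)$, while $(s+\ep)|q_s|\lesssim\beta$. The corresponding bounds hold for derivatives. Therefore
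\begin{equation}\label{Dua}
Du^a=rqq_s\,e_1\otimes e_2+\mathcal E.
\end{equation}
With $\zeta=\Theta u^a-\theta e_2$, this yields
\[
\mathsf C(\nabla u^a,\nabla\zeta)=\tfrac12r\sigma_s(q\Theta)_s-rqq_sh^a_s\,\theta_x+\mathcal E\,\nabla z+\mathcal E\,(s+\ep)^{-1}\Theta.
\]
After multiplication by $\nu$, each of the last three terms contributes $O(\ep)$ to the $\Y^1$ norm. For the first of them this is because $\nu rqq_sh^a_s\in\mathcal O$. For the second it is because $\|\mathcal E\|_\F\lesssim1$. For the third we use Hardy's inequality, and $\nu(s+\ep)^{-1}\le\ep$ for the interior norm.

The remaining term is
\[
\frac\nu2\iint r\sigma_s(q\Theta)_s=-\frac12\iint rq\sigma_{YY}\Theta+\frac\ep2\int_\R rq\sigma_Y\Theta\Big|_{s=1}.
\]
The first integral cancels $\frac12\iint\sigma_x\Theta$, by~\eqref{prandtl}. In the second, $\sigma_Y$ and $\sigma_{xY}$ are $O(\ep\beta)$ at $Y=1/\ep$, and $\|\Theta(\cdot,1)\|_{L^2}\le\ep^{-1}\|z\|_\T$. So it also contributes $O(\ep)$.
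\end{proof}

\subsection{Derivative splitting}\label{s:split}

We write
\[
\mathcal F\big((h^a,\tau^a,p^a)+Z\big)=\mathcal F(h^a,\tau^a,p^a)+LZ+\mathcal Q(Z),
\]
where $L=(L^1,L^2)$ is the derivative. All coefficients below are evaluated at the approximate solution. We set
\[
A=D^2W(V),\qquad\vartheta=\Upsilon(M^2p),\qquad m=-M^2\tau\,\Upsilon'(M^2p)\asymp M^2.
\]
The functions $\vartheta-1$ and $m$ are $O(M^2)$ in $\mathcal M$. Then
\begin{equation}\label{L}
\begin{aligned}
L^1Z[z]&=\iint Av\cdot z_x-g(\phi\Theta_x+t\theta)+\pi(\theta_s-\vartheta\Theta_x)-\mathcal V[Z,z],\\
L^2Z&=\phi_s-\vartheta t+m\pi.
\end{aligned}
\end{equation}

To describe $\mathcal V$, let $J$ be the derivative of the map $V\mapsto u$. It is an invertible matrix, and $\nabla u=J\nabla V$ and $\zeta=-\tau Jz$. The viscous term in~\eqref{F1} is thus $-\nu\iint\mathsf C(J\nabla V,\nabla(\tau Jz))$. With $f=(v,\phi_s)$, its derivative is $-\mathcal V$, where
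\begin{equation}\label{V}
\mathcal V[Z,z]=\nu\iint\tau\,\mathsf C(J\nabla v,J\nabla z)+\gamma_1(\nabla V,f,\nabla z)+\gamma_2(\nabla V,\nabla v,z)+\gamma_3(\nabla V,\nabla V,f,z).
\end{equation}
Here the $\gamma_i$ are multilinear forms with coefficients in $\mathcal M$. Since $(s+\ep)|\nabla V|\lesssim\beta$, Hardy's inequality gives
\begin{equation}\label{Vbound}
|\mathcal V[Z,z]|\lesssim E(Z)\,\ep\|\nabla z\|,\qquad E(Z)=\|\alpha f\|+\ep\|\nabla v\|.
\end{equation}
We also have $\iint t\theta=\iint(\int_s^1t)\theta_s$. Together with~\eqref{dual} and Lemma~\ref{l:prod}, these facts show that $L:\X^0\to\Y^0$ is bounded uniformly in $\nu$ and $M$. The same holds for the operator $L_x$ obtained by differentiating the coefficients in $x$, and for the corresponding difference quotients.

\begin{prop}[Nonlinear estimate]\label{p:nl}
There is a $\delta>0$ such that, whenever $\mu\|Z_i\|_{\X^1}\le\delta$ for $i=1,2$,
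\[
\|\mathcal Q(Z_1)-\mathcal Q(Z_2)\|_{\Y^1}\lesssim\mu\big(\|Z_1\|_{\X^1}+\|Z_2\|_{\X^1}\big)\|Z_1-Z_2\|_{\X^1}.
\]
\end{prop}
\begin{proof}
We expand all coefficients in power series in $\tilde f=(v,\phi_s,M^2\pi)$, which satisfies $\|\tilde f\|_\B\lesssim\|Z\|_{\X^1}$. By Cauchy's estimates, the coefficients of degree $n$ have norm at most $C^n$ in $\mathcal M$. It suffices to show that for $n\ge2$ the $n$-linear terms of $\mathcal Q$ have norm at most $C^n\mu^{n-1}$ as maps from $(\X^1)^n$ to $\Y^1$. We normalize each argument to have norm one.

The terms coming from $\mathcal F^2$, $u_2$, and $|u|^2$ are products of $n$ components of $\tilde f$. By Lemma~\ref{l:prod}, their $\B$ norm is at most $C^n\mu^{n-1}$. This suffices, by the second item of Lemma~\ref{l:atoms}.

The terms coming from $H(p)$ have the form $\iint\pi f_1\Theta_x$, where $\|f_1\|_\B\le C^n\mu^{n-2}$. We split $\pi=\pi^{\mathrm{lo}}+\pi^{\mathrm{hi}}$ at the frequency $|\xi|=1/\nu$. The bounds for $\pi$ and $\pi_x$ in $\A$ give $\|\pi^{\mathrm{hi}}\|+\|\pi_x^{\mathrm{hi}}\|\lesssim\ep$. Together with the bound for $\pi_s+gt$ in $L^2$, they also give $\|\pi^{\mathrm{lo}}\|_\B\lesssim1$. So $\pi^{\mathrm{lo}}f_1$ is treated as before. For the other part, Lemma~\ref{l:emb} gives
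\[
\|\pi^{\mathrm{hi}}f_1\|_\A+\|(\pi^{\mathrm{hi}}f_1)_x\|_\A\lesssim\ep^{-1}\big(\|f_1\|_{L^\infty}+\|\pd_xf_1\|_{L^2L^\infty}\big)\big(\|\pi^{\mathrm{hi}}\|+\|\pi^{\mathrm{hi}}_x\|\big)\lesssim\mu\|f_1\|_\B.
\]

Finally, the viscous term is linear in $\nabla V$ where it multiplies $\nabla z$, and quadratic in $\nabla V$ where it multiplies $\Theta$. Each factor $\ep\nabla V$ becomes either $\ep\nabla v$ or $\ep\nabla V^a$. Since $n\ge2$, we can attach a component of $\tilde f$ to each factor of the second kind. Both $\ep\nabla v$ and $\ep\tilde f\,\nabla V^a$ are bounded in $\F$, and each further component of $\tilde f$ costs a factor $C\mu$ in $\F$, by Lemma~\ref{l:prod}. The last two items of Lemma~\ref{l:atoms} give the required bound.
\end{proof}

\section{Analysis of the linearization}\label{s:lin}

\subsection{Estimates for weak solutions}

We will also need a homotopy. For $\varsigma\in[0,1]$, let $L_\varsigma$ be given by~\eqref{L} and~\eqref{V}, with the coefficients evaluated at $\varsigma(h^a,\tau^a,p^a)+(1-\varsigma)(s,1,0)$ and with $\varsigma g$ in place of $g$. The bounds of Section~\ref{s:split} and the first item of Lemma~\ref{l:coer} hold uniformly in $\varsigma$. In this subsection we continue to write $g$ for $\varsigma g$.

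\begin{defn}[Null sequences]
A null sequence consists of $(\nu_n,M_n)\to0$, numbers $\varsigma_n\in[0,1]$, and perturbations $Z_n$ with $\|Z_n\|_{\X^0}\le1$, such that
\[
L_{\varsigma_n}Z_n=(F_n+\mathcal IP_n,G_n),\qquad\ell_n\|(F_n,G_n)\|_{\Y^0}\to0.
\]
The pressures $P_n$ are required to be bounded in $C^1$ and supported in a fixed bounded interval.
\end{defn}

We usually omit the index $n$. The equation $L^2Z=G$ shows that along a null sequence
\begin{equation}\label{tphi}
\|v-\nabla\phi\|_\A=\|t-\phi_s\|_\A=o(1).
\end{equation}

\begin{lem}[Weighted estimate]\label{l:virial}
There are $c,C,R_0>0$ with the following property. Let $w=\varpi^2$, where $\varpi(x)\ge0$ is smooth, bounded, and nonincreasing, and $|\varpi'|+|\varpi''|+|\varpi'''|\le C_\varpi\alpha^2$. Along every null sequence,
\begin{multline}\label{virial}
c\int|w'||\nabla\phi|_2^2+c\nu\|\varpi\nabla v\|^2\le C\int\big(\beta^2w|\nabla\phi|_2^2+|w''||\phi|_2|\nabla\phi|_2\big)\\
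+C\int_{|x|\le R_0}|w'|\big(|\phi|_2^2+|\phi_x|_2^2\big)+\Big|\int P'w\,\phi(\cdot,1)\Big|+o(1).
\end{multline}
The constants $c$, $C$, and $R_0$ do not depend on $\varpi$.
\end{lem}
\begin{proof}
We test the equation with $z=((w\phi)_x,wt)=wv+w'\phi e_1$. Here $(z_x,\theta_s)=\pd_x(z,w\phi_s)$, so Lemmas~\ref{l:emb} and~\ref{l:prod} give $\|z\|_\T\lesssim_\varpi\ell$. Hence $F[z]=o(1)$. Also $\mathcal IP[z]=-\int P'w\phi(\cdot,1)$. We treat the terms of $L^1Z[z]$ in three steps.

\textbf{Step 1}: The pressure. We have $\theta_s-\vartheta\Theta_x=(w(G-m\pi))_x+w\vartheta_xt$, and so
\[
\iint\pi(\theta_s-\vartheta\Theta_x)=\iint\pi(wG)_x-\tfrac12(wm)_x\pi^2+w\vartheta_x\pi t.
\]
The first term is at most $C\|\pi\|_\A(\|wG\|_\A+\ep\|(wG)_x\|)=o(1)$. The other two are at most $C_\varpi M^2\|\alpha(\pi,t)\|^2=o(1)$.

\textbf{Step 2}: The other inviscid terms. Integration by parts in $x$ gives
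\begin{multline*}
\iint Av\cdot z_x-g(\phi\Theta_x+t\theta)\\=\iint w'\big(\tfrac12Av\cdot v-g\phi t+\phi_x(Av)_1\big)-\tfrac12wA_xv\cdot v+w''\phi\,(Av)_1.
\end{multline*}
By~\eqref{tphi} we may replace $v$ with $\nabla\phi$, at the cost of an error $o(1)$. Then $\int_0^1\phi t\,ds$ becomes $\frac12\phi(x,1)^2$, and Lemma~\ref{l:coer} applies to the first two terms in the parentheses. For the third, we enlarge $R_0$ so that $A$ is close to $I$ when $|x|\ge R_0$, and we use Cauchy's inequality when $|x|\le R_0$. The $s$-integral of the expression in parentheses is then at least
\[
c|\nabla\phi|_2^2-C\mathbf 1_{\{|x|\le R_0\}}\big(|\phi|_2^2+|\phi_x|_2^2\big).
\]
We also have $w'\le0$ and $|A_x|\lesssim\beta^2$.

\textbf{Step 3}: The viscous terms. By~\eqref{Vbound}, the part $w'\phi e_1$ of $z$ contributes $o(1)$. Every term in which a derivative falls on $\varpi$ also contributes $o(1)$, because it carries a spare factor $\ep$. Let $\zeta_1=\varpi\sqrt\tau Jv$. From~\eqref{V}, \eqref{tphi}, and $\ep|\nabla V|\lesssim\beta$, we obtain
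\[
\mathcal V[Z,z]\ge\nu\iint\mathsf C(\nabla\zeta_1,\nabla\zeta_1)-C\iint w\big(\ep\beta|\nabla v||\nabla\phi|+\beta^2|\nabla\phi|^2\big)+o(1).
\]
Korn's inequality~\eqref{korn} and Cauchy's inequality then give
\[
\mathcal V[Z,z]\ge c\nu\|\varpi\nabla v\|^2-C\int\beta^2w|\nabla\phi|_2^2+o(1).
\]
We insert the three steps into the identity $-L^1Z[z]=-F[z]-\mathcal IP[z]$ to obtain~\eqref{virial}.
\end{proof}

Next we show that a local norm of $\phi$ controls the whole perturbation.

\begin{lem}[Control by the displacement]\label{l:compact}
Consider a null sequence for which $P\to0$ in $C^1$ and $\phi\to0$ in $L^2(S_R)$ for every $R$. Then $\|Z\|_{\X^0}\to0$.
\end{lem}
\begin{proof}
We divide the proof into three steps.

\textbf{Step 1}: $E(Z)\to0$. For $\nu\le\delta\le1$, we compare $\phi_x$ with its average over $(x+\delta,x+2\delta)$. This gives
\[
\|\phi_x\|_{L^2(S_R)}\lesssim\delta^{1/2}[\phi_x]+\delta^{-1}\|\phi\|_{L^2(S_{R+2})}.
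\]
Hence $\phi_x\to0$ in $L^2(S_R)$ for every $R$.

Apply Lemma~\ref{l:virial} with $w=\exp(-K\int_{-\infty}^x\alpha^2)$. This weight is bounded above and away from zero, and $|w'|=K\alpha^2w$. Since $\beta\le\alpha$, a large fixed $K$ lets us absorb the term containing $\beta^2w$. Since $|w''/w'|\to0$ as $|x|\to\infty$, the term containing $w''$ is absorbed outside some $S_R$. Inside $S_R$ it tends to zero, as do all the other terms on the right. With~\eqref{tphi}, we conclude that $E(Z)\to0$.

\textbf{Step 2}: Half a derivative. The multiplier $\mathsf k/(\mathrm i\xi)$ is bounded, so we may test with $z=\mathsf k\,\pd_x^{-1}v$. Then $(z_x,\theta_s)=\mathsf k(v,\phi_s)$ and $\|z\|_\T\lesssim1$. The data contribute $o(1)$, and by~\eqref{Vbound} and Step 1 so does $\mathcal V$. The pressure contributes $\langle\pi,\phi_s\rangle-\langle\vartheta\pi,t\rangle$, which is $o(1)$ by~\eqref{tphi}. What remains is
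\[
\langle A\nabla\phi,\nabla\phi\rangle-2g\langle\phi,\phi_s\rangle=o(1).
\]

Write $\Delta f=f(x,\cdot)-f(x',\cdot)$, so that $\Delta(A\nabla\phi)=A(x,\cdot)\Delta\nabla\phi+(\Delta A)\nabla\phi(x',\cdot)$. By~\eqref{mgamma}, the second summand contributes at most $C\|\alpha\nabla\phi\|[\nabla\phi]=o(1)$. We apply the first item of Lemma~\ref{l:coer} to $\Delta\nabla\phi$ and obtain
\[
c[\nabla\phi]^2\le C\int_{|x|\le R_0}\int_\R\frac{|\Delta\phi|_2^2}{|x-x'|^2}\,dx'\,dx+o(1)\le C\|\alpha\nabla\phi\|^2+o(1).
\]
In the last step we bounded $\Delta\phi$ by an integral of $\phi_x$ when $|x-x'|\le1$, and used the triangle inequality otherwise. Since $\ep\|v\|\le E(Z)$, we conclude from~\eqref{tphi} that $\|(v,\phi_s)\|_\A\to0$.

\textbf{Step 3}: The pressure. We use the operator $\mathcal B$ from Lemma~\ref{l:pde}. First take $z=\mathcal B(\Lambda\pi)=\Lambda\mathcal B\pi$. Since $\nu\le\Lambda^{-1}$,
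\[
\|z\|_\T\lesssim\|\Lambda^{-1/2}\nabla z\|\lesssim\|\Lambda^{1/2}\pi\|\lesssim1.
\]
By~\eqref{dual}, \eqref{Vbound}, and the previous steps, all terms of the equation other than $\iint\pi(\theta_s-\Theta_x)=\|\Lambda^{1/2}\pi\|^2$ tend to zero. Hence $\|\Lambda^{1/2}\pi\|\to0$.

Next take $z=\mathcal B(\alpha^2\pi)$, for which $\|\alpha^{-1}\nabla z\|\lesssim1$. The dual form of the second item of Lemma~\ref{l:emb} gives $\|z\|_\T\lesssim\ell$, so $F[z]=o(1)$. The other terms give $\|\alpha\pi\|^2\lesssim E(Z)+M^2+\|P\|_{C^1}+o(1)$, which tends to zero. Finally, we differentiate $L^2Z=G$ in $x$ to see that $\ep\|M^2\pi_x\|\to0$.
\end{proof}

We now identify the limit of the displacement.

\begin{lem}[The inviscid limit of the linearization]\label{l:limit}
Consider a null sequence with $\varsigma_n=1$ and $P_n\to P$ in $C^1$. Suppose that $\phi_n\rightharpoonup\phi$ in $H^1(S_R)$ for every $R$. Then $\phi\in{}_0H^1$, and $Q_0[\phi,\theta]=\int P\,\theta(\cdot,1)$ for all $\theta\in{}_0H^1$.
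\end{lem}
\begin{proof}
We have $\alpha\nabla\phi\in L^2$. For $\chi\in C_c^\infty(\R\times(0,1])$ we test with $z=(\chi_x,\chi_s)$, which is bounded in $\T$. The viscous terms tend to zero by~\eqref{Vbound}, and the pressure term is $\iint\pi(1-\vartheta)\chi_{xs}=o(1)$. By~\eqref{tphi} and the second item of Proposition~\ref{p:approx},
\begin{equation}\label{limx}
Q_0[\phi,\chi_x]=\int P\,\chi_x(\cdot,1).
\end{equation}
To remove the $x$-derivative we must show that no vorticity enters from upstream.

Let $\varpi_1$ be smooth and nonincreasing, equal to $1$ on $(-\infty,-2]$ and to $0$ on $[-1,\infty)$. Apply Lemma~\ref{l:virial} with $w_T=\varpi_1(x/T)^2$ for large $T$. This weight vanishes on $[-R_0,R_0]$ and on the supports of the $P_n$, and $|w_T''|\lesssim T^{-2}\mathbf 1_{[-2T,-T]}\lesssim\beta^2$. Since $\beta^2=\jx^{-1/4}\alpha^2$, lower semicontinuity gives
\begin{equation}\label{upstream}
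\int|w_T'||\nabla\phi|_2^2\lesssim\limsup_n\int_{x\le-T}\beta^2|\nabla\phi_n|_2^2\lesssim T^{-1/4}.
\end{equation}

Given $\theta\in C_c^\infty(\R\times(0,1])$, take $\chi=-(1-w_T)\int_x^\infty\theta\,dx'$ in~\eqref{limx}. For large $T$ we have $\chi_x=\theta+w_T'\bar\theta$, where $\bar\theta(s)=\int_\R\theta\,dx$. By~\eqref{upstream} and the Cauchy-Schwarz inequality,
\[
|Q_0[\phi,w_T'\bar\theta]|\lesssim_\theta\int\big(|w_T'|+|w_T''|\big)|\nabla\phi|_2\lesssim T^{-1/8}+T^{-3/4}\|\alpha\nabla\phi\|.
\]
Letting $T\to\infty$ gives $Q_0[\phi,\theta]=\int P\theta(\cdot,1)$. By density, this holds for all compactly supported $\theta\in{}_0H^1$. The second item of Lemma~\ref{l:coer} then shows that $\phi\in{}_0H^1$, and the identity extends to all $\theta\in{}_0H^1$.
\end{proof}

\subsection{Existence of weak solutions}

From now on $\mathfrak C$ is a set of complementary pressures that is compact in $C^2$, with supports in a fixed bounded interval. For $\Pi\in\mathfrak C$ we consider the problem
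\begin{equation}\label{bordered}
LZ-\mathcal I(c\cdot\Pi)=(F,G),\qquad\mathcal N_\Pi\phi=e
\end{equation}
for the unknowns $Z$ and $c\in\R^d$.

\begin{prop}[Weak solutions]\label{p:weak}
For all small $\nu$ and $M$, all $\Pi\in\mathfrak C$, and all $(F,G,e)\in\Y^0\times\R^d$, problem~\eqref{bordered} has a unique solution in $\X^0\times\R^d$. It satisfies
\begin{equation}\label{weakest}
\|Z\|_{\X^0}+|c|\lesssim\ell\|(F,G)\|_{\Y^0}+|e|.
\end{equation}
\end{prop}
\begin{proof}
We divide the proof into three steps.

\textbf{Step 1}: The estimate. If~\eqref{weakest} fails, then there is a null sequence with $\varsigma_n=1$, $P_n=c_n\cdot\Pi_n$, $\|Z_n\|_{\X^0}+|c_n|=1$, and $\mathcal N_{\Pi_n}\phi_n\to0$. Along a subsequence we have $\Pi_n\to\Pi\in\mathfrak C$, $c_n\to c$, and $\phi_n\rightharpoonup\phi$ in $H^1(S_R)$ for every $R$. By Lemmas~\ref{l:limit} and~\ref{l:comp}, $(\phi,c)=0$. Rellich's theorem and Lemma~\ref{l:compact} then give $\|Z_n\|_{\X^0}\to0$, a contradiction.

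\textbf{Step 2}: Constancy of the index. Lemma~\ref{l:compact} also shows, by contradiction, that there is an $R$ such that
\[
\|Z\|_{\X^0}\lesssim\ell\|L_\varsigma Z\|_{\Y^0}+\|\phi\|_{L^2(S_R)}
\]
for all small $\nu$ and $M$ and all $\varsigma\in[0,1]$. Fix such $\nu$ and $M$. The map $Z\mapsto\phi|_{S_R}$ is compact from $\X^0$ to $L^2(S_R)$. So $L_\varsigma$ is a continuous family of semi-Fredholm operators, and its index is constant~\cite[Theorem IV.5.17]{KaB}.

\textbf{Step 3}: The endpoint $\varsigma=0$. Set $\mathbf u=(-t,\phi_x)$ and $\zeta=(\Theta,-\theta)$. The equation $L_0Z=(F,G)$ reads
\[
\iint\mathbf u_x\cdot\zeta-\pi\dv\zeta+\nu\,\mathbb S\mathbf u:\nabla\zeta=F[z],\qquad\phi_s-t+M^2\pi=G.
\]
The $x$-derivative of the second equation is $\dv\mathbf u+M^2\pi_x=G_x$. If the data vanish, then $\zeta=\mathbf u$ and Korn's inequality give $\mathbf u=0$, and hence $\phi=0$. Testing with $z=\mathcal B\pi$ then gives $\pi=0$.

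Now suppose that the frequencies of the data lie in a compact symmetric subset of $\R\setminus\{0\}$. We work among functions with the same property, on which $\pd_x$ is invertible. For $M>0$ we substitute $\pi=M^{-2}(G-\pd_x^{-1}\dv\mathbf u)$. The resulting bilinear form is the sum of an antisymmetric form and the coercive viscous form, so the Lax-Milgram lemma applies. For $M=0$ we remove $G$ using $\mathcal B$, apply the Lax-Milgram lemma to solenoidal fields, and recover $\pi$ from the surjectivity of the divergence. In both cases we set $\phi=\pd_x^{-1}\mathbf u_2$.

Such data are dense in $\Y^0$, and the range of $L_0$ is closed. So $L_0$ is an isomorphism, and $L=L_1$ has index zero. The operator in~\eqref{bordered} then has index zero as well, and it is injective by Step 1.
\end{proof}

\subsection{Tangential and normal derivatives}

\begin{prop}[Strong solutions]\label{p:strong}
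If $(F,G)\in\Y^1$, then the solution in Proposition~\ref{p:weak} has $Z\in\X^1$, and
\[
\|Z\|_{\X^1}+|c|\lesssim\ell^2\big(\|(F,G)\|_{\Y^1}+|e|\big).
\]
\end{prop}
\begin{proof}
We divide the proof into three steps.

\textbf{Step 1}: Tangential derivatives. We apply~\eqref{weakest} to difference quotients in $x$. In the limit, $Z_x\in\X^0$ solves~\eqref{bordered} with $c$ replaced by $0$, and with data
\[
(F_x,G_x)+\mathcal I(c\cdot\Pi')-L_xZ\qquad\text{and}\qquad-\int\Pi'\phi(\cdot,1).
\]
Therefore
\[
N:=\|Z\|_{\X^0}+\|Z_x\|_{\X^0}+\|(F,G)\|_{\Y^1}\lesssim\ell^2\big(\|(F,G)\|_{\Y^1}+|e|\big).
\]
By Lemma~\ref{l:emb}, $N$ controls the $L^2$ norms of $v_x$, $\phi_{xs}$, and $\pi_x$. It remains to bound the other terms in $\|Z\|_{\X^1}$ by $CN$.

\textbf{Step 2}: Qualitative normal regularity. Define the symmetric matrix $\mathsf A$ by
\[
\mathsf A\mathbf a\cdot\mathbf a=\tau\,\mathsf C(J\mathbf a\otimes e_2,J\mathbf a\otimes e_2).
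\]
Its entries lie in $\mathcal M$. It is uniformly positive definite, because the symmetric part of a rank one matrix controls that matrix.

Restrict the equation to test functions in $C_c^\infty(S)^2$, and keep on the left only the terms that $N$ does not control. By~\eqref{L}, \eqref{V}, and~\eqref{classM},
\begin{equation}\label{normal}
\pd_s\mathsf T-gt\,e_1=f_0,\qquad\mathsf T=\nu\mathsf Av_s-\pi e_1+\nu\mathsf b\,\phi_s,\qquad\|f_0\|\lesssim N.
\end{equation}
The vector $\mathsf b$ comes from $\gamma_1$, and it satisfies $\ep|\mathsf b|+\nu|\mathsf b_s|\lesssim\beta$. In particular $\mathsf T_s\in L^2$.

Let $a=(\mathsf A^{-1})_{11}\asymp1$ and $a'=(\mathsf A^{-1}\mathsf b)_1$. We take the first component of $\mathsf A^{-1}\mathsf T$ and substitute $\phi_s=\vartheta t+G-m\pi$. This gives
\[
\nu m\pi_x+(a+\nu m_x+\nu a'm)\pi=\nu(\vartheta t+G)_x+\nu a'(\vartheta t+G)-(\mathsf A^{-1}\mathsf T)_1.
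\]
The right side and its $s$-derivative are in $L^2$, and the coefficient of $\pi$ is at least $a/2$. If $M=0$, then $\pi_s\in L^2$ at once. If $M>0$, this is a damped ordinary differential equation in $x$ with parameter $s$. Differentiating Duhamel's formula in $s$ shows that $\pi_s$ and $\pi_{xs}$ are in $L^2$. In both cases it follows that $\phi_{ss}$ and $v_{ss}$ are in $L^2$.

\textbf{Step 3}: Normal estimates. Let $\omega=\pi_s+gt$. Differentiating $L^2Z=G$ gives
\[
\phi_{ss}=-m\omega+f_1,\qquad f_1=(\vartheta t+G)_s-m_s\pi+gmt,\qquad\ep\|f_1\|+\nu\|\pd_xf_1\|\lesssim N.
\]
We expand the derivative in~\eqref{normal} and find that
\begin{equation}\label{normal2}
\|\nu\mathsf Av_{ss}-\omega e_1\|\lesssim N+\ep\|\phi_{ss}\|\lesssim N+\ep\|\omega\|.
\end{equation}
The first component of $v_{ss}$ is $\pd_x\phi_{ss}$. Applying $\mathsf A^{-1}$ in~\eqref{normal2} therefore yields
\[
\|\nu m\omega_x+a\omega\|\lesssim N+\ep\|\omega\|.
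\]
We pair this expression with $\omega$ and integrate by parts in $x$. For small $\nu$ this gives $\|\omega\|\lesssim N$. It follows that $\nu\|M^2\omega_x\|\lesssim N$, and then $\nu\|v_{ss}\|\lesssim N$ by~\eqref{normal2}.

Since $\pi_s=\omega-gt$ and $\ep[\omega]\lesssim\|\omega\|$, these bounds give $\|M^2\pi\|_\B\lesssim N$. Finally, $\|\phi_s\|_\B\lesssim N$ follows from $L^2Z=G$ and Lemma~\ref{l:prod}.
\end{proof}

\section{Conclusion}\label{s:con}

\subsection{Abstract construction}

\begin{thm}[Viscous waves near an admissible flow]\label{t:abs}
Let $h_0$ be admissible, let $h_M$ and $P_M$ be as in Proposition~\ref{p:euler}, and let $P_*\in C_c^\infty(\R)$. The following hold for all small $\nu$ and $M$, uniformly in $\Pi\in\mathfrak C$.
\begin{enumerate}
\item There is a unique $(Z,c)\in\X^1\times\R^d$, with $\|Z\|_{\X^1}\le\nu^{1/3}$ and $\mathcal N_\Pi\phi=0$, such that $(h^a,\tau^a,p^a)+Z$ solves~\eqref{weak} with $P=P_M+\ep P_*+c\cdot\Pi$. It is a strong solution.
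\item We have $\|Z\|_{\X^1}+|c|\lesssim\ep\ell^2$, and $(Z,c)$ depends continuously on $\Pi$.
\item The estimates in the third item of Theorem~\ref{T1} hold, and $\mathcal D=\ep D_M+O(\nu^{3/4}\ell^3)$.
\end{enumerate}
\end{thm}
\begin{proof}
The equation is~\eqref{bordered} with $e=0$ and
\[
(F,G)=\mathcal I(P_M+\ep P_*)-\mathcal F(h^a,\tau^a,p^a)-\mathcal Q(Z).
\]
By Propositions~\ref{p:approx}, \ref{p:nl}, and~\ref{p:strong}, solving this linear problem defines a map on the ball $\|Z\|_{\X^1}\le\nu^{1/3}$. It sends $0$ to a point of norm $O(\ep\ell^2)$, and its Lipschitz constant is $O(\ell^2\mu\nu^{1/3})=O(\nu^{1/12}\ell^3)$. So it is a contraction, and its fixed point satisfies $\|Z\|_{\X^1}+|c|\lesssim\ep\ell^2$. Continuity in $\Pi$ follows by applying Proposition~\ref{p:strong} to the difference of two solutions.

Lemma~\ref{l:emb} gives
\[
\|(v,\phi_s,M^2\pi)\|_{L^\infty}\lesssim\nu^{1/4}\ell^3,\qquad\|\phi\|_{L^\infty}\le\|\phi_s\|_{L^\infty L^2}\lesssim\ep\ell^3.
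\]
In particular, we have a strong solution. By Step 1 in the proof of Proposition~\ref{p:approx}, the functions $h^a-h_M$, $p^a-p_M$, and $u^a-u_M-(q-U)e_1$ are uniformly $O(\ep)$. This proves the expansion.

For the drag, note that $\ep\|\nabla(u-u^a)\|\lesssim E(Z)\lesssim\ep\ell^2$. By~\eqref{decay} and~\eqref{Dua} we also have $\ep\|\nabla u^a\|\lesssim\ep^{1/2}$. The coefficients of $\mathsf C$ differ from those of the approximate solution by $O(\nu^{1/4}\ell^3)$. Hence~\eqref{Dua} and $h_s^a=1/(rq)+O(s+\ep)$ give
\[
\mathcal D=\nu\iint_S\big(rq+O(s+\ep)\big)q_s^2+O(\nu^{3/4}\ell^3).
\]
We change variables to $Y=s/\ep$. Since $\iint(1+Y)q_Y^2\,dY\,dx\lesssim1$, the first term equals $\ep D_M+O(\nu)$.
\end{proof}

\subsection{PDE construction}\label{s:pde}

\begin{proof}[Proof of Theorem~\ref{T1}]
The wave is admissible by Lemma~\ref{l:adm}. By Lemma~\ref{l:comp} we may choose a complementary $\Pi^0$ supported in $I$. The first item is then Proposition~\ref{p:euler}. The second, third, and fourth follow from Theorem~\ref{t:abs}, with $\mathfrak C=\{\Pi^0\}$ and $P_*=0$, and from Proposition~\ref{p:prandtl}.

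In the nondegenerate case $P_M=0$ and $P=c\Pi^0$. By~\eqref{drag},
\begin{equation}\label{balance}
c\int(\Pi^0)'\eta\,dx=\ep\big(D_0+o(1)\big)\qquad\text{as }(\nu,M)\to0.
\end{equation}
The integral tends to $-\mathcal N_{\Pi^0}\pd_xh_0\ne0$. So $|c|\asymp\ep$, which is the fifth item.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
The function $\Gamma$ is continuous and integrable, tends to zero at infinity, and has integral zero. It is not identically zero, because $\hat\Pi$ is a nonzero entire function and $\eta_0'\not\equiv0$. Hence $\max\Gamma=\Gamma(a_*)>0$ for some $a_*$.

\textbf{Step 1}: Locking. Let $\kappa>\kappa_*$, so that $\kappa\Gamma(a_*)>D_0$. Choose $a_1<a_*<a_2$ such that $\Gamma>0$ on $[a_1,a_2]$ and $\kappa\Gamma(a_1)=\kappa\Gamma(a_2)=D_0/2$. The translates $\Pi(\cdot-a)$ with $a\in[a_1,a_2]$ form a compact set of complementary pressures. Theorem~\ref{t:abs} provides solutions with $P=c(a)\Pi(\cdot-a)$, where $c$ is continuous. As in~\eqref{balance}, $c(a)/\ep\to D_0/\Gamma(a)$ uniformly on $[a_1,a_2]$.

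The limit is less than $\kappa$ at $a_*$ and equals $2\kappa$ at both endpoints. By the intermediate value theorem, $c(a_\pm)=\kappa\ep$ for some $a_-\in(a_1,a_*)$ and $a_+\in(a_*,a_2)$. Moreover, $\kappa\Gamma(a_\pm)\to D_0$, so $a_\pm$ stay away from $a_*$.

\textbf{Step 2}: Nonuniqueness. Translating these two solutions gives waves driven by $\kappa\ep\Pi$, with surfaces $\eta_0(\cdot+a_\pm)+o(1)$. They are distinct, because $a_+-a_-$ is bounded below. The flat flow $h_0=s$ is also admissible, and it has $d=0$. Theorem~\ref{t:abs} with $P_*=\kappa\Pi$ gives a third wave, for which $\eta=o(1)$.

\textbf{Step 3}: Sharpness. Suppose that a sequence as in the third item exists. Since $h_s=1/(\varrho u_1)$ and $h_x=u_2/u_1$, the gradients $\nabla h_n$ are bounded, $\pd_sh_n$ is bounded below, and $\eta_n\to\eta_0$ uniformly. By~\eqref{drag},
\[
\mathcal D_n/\ep_n=\kappa\int\Pi'(x-a_n)\eta_n\,dx\le\kappa\max\Gamma+o(1).
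\]
In the variables $(x,Y)$, the left side is the integral of $\mathsf C(\mathbf g_n,\mathbf g_n)$, where $\mathbf g_n=(\ep_n\pd_xu_n,\pd_Yu_n)$. By~\eqref{korn}, $\mathbf g_n$ is bounded in $L^2$. In these variables $u_n\to q_0e_1$ and $\nabla h_n\to e_2/q_0$ locally uniformly. So $\mathbf g_n\rightharpoonup(0,\pd_Yq_0\,e_1)$ on compact sets, and lower semicontinuity gives $\liminf\mathcal D_n/\ep_n\ge D_0$. Hence $\kappa\ge\kappa_*$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T3}]
At the flat flow the form $Q_0$ is coercive, since $g<1$. For small $\delta_0$, the implicit function theorem therefore gives a solution of~\eqref{euler} with $P_0=P$ and $\|h_0-s\|_{H^3}\lesssim\delta_0$. By elliptic regularity it is smooth, with bounded derivatives. Since $\nabla h_0-e_2$ is uniformly small, this flow is admissible and its form $Q_0$ is coercive. Thus $d=0$ and $P_M=P$, and Theorem~\ref{t:abs} with $P_*=0$ completes the proof.
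\end{proof}

\appendix
\section{Embeddings and products}

\begin{lem}[Embeddings]\label{l:emb}
The following hold.
\begin{enumerate}
\item $\|f\|_\A\lesssim\min\{\ep^{-1}\|f\|,\|f\|+\|f_x\|\}$, $\|f_x\|\lesssim\|f\|_\A+\|f_x\|_\A$, and $\|\Lambda^{-1/2}f_x\|\lesssim\|f\|_\A+\ep\|f_x\|$.
\item $\|\jx^{-1/2}f\|\lesssim\ell\|\Lambda^{1/2}f\|$.
\item $\|f\|_{L^\infty L^2}+\ep\|f_s\|_{L^\infty L^2}\lesssim\ell^{1/2}\|f\|_\B$ and $\|f\|_{L^\infty}+\|f_x\|_{L^2L^\infty}\lesssim\mu\|f\|_\B$.
\item $\|f\|_{L^\infty L^2}+\nu^{1/4}\|f\|_{L^2L^\infty}\lesssim\|f\|_\F$.
\item Each $z\in\T$ splits as $z=z^\flat+z^\sharp$, with $\|z^\flat\|_{L^\infty}+\|z^\sharp\|_{L^2L^\infty}\lesssim\mu\|z\|_\T$.
\end{enumerate}
\end{lem}
\begin{proof}
The first item is a comparison of symbols. For the others we use the inequality
\begin{equation}\label{agmon}
|f|_\infty^2\lesssim|f|_2^2+|f|_2|f_s|_2,
\end{equation}
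which gives the fourth item at once. Split $f=f^\flat+f^\sharp$ at the frequency $|\xi|=1$. Since $\int_{|\xi|\le1}\Lambda^{-1}\lesssim\ell$,
\begin{equation}\label{lowhigh}
\|f^\flat\|_{L^\infty L^2}\lesssim\ell^{1/2}\|\Lambda^{1/2}f\|,\qquad\|f^\sharp\|\le\|\Lambda^{1/2}f\|.
\end{equation}
For the second item we use~\eqref{lowhigh} where $|x|\le1/\nu$, and $\jx^{-1/2}\le\ep$ elsewhere. The fifth follows from~\eqref{agmon} and~\eqref{lowhigh}, because $\|\Lambda^{1/2}z\|+\ep\|z_s\|\lesssim\|z\|_\T$.

In the third item, the bound for $\|f\|_{L^\infty L^2}$ follows from~\eqref{lowhigh} and the first item. Next, $\|f\|_\B^2$ controls $\int(\nu\langle\xi\rangle+\nu^2\xi^2)|\hat f_s|_2^2$, and the reciprocal of this weight has integral $O(\ell/\nu)$. This bounds $\|f_s\|_{L^\infty L^2}$, and~\eqref{agmon} then bounds $\|f\|_{L^\infty}$.

Finally, let $\|f\|_\B=1$, and let $f_j$ be the part of $f$ with $\langle\xi\rangle\asymp2^j$. Then
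\[
\|\pd_xf_j\|\lesssim\min\{2^{-j/2},\ep^{-1}2^{-j}\},\qquad\|\pd_x\pd_sf_j\|\lesssim\min\{\ep^{-1}2^{j/2},\nu^{-1}\}.
\]
By~\eqref{agmon}, $\|\pd_xf_j\|_{L^2L^\infty}\lesssim\nu^{-1/4}\min\{1,(\nu2^j)^{-1/2}\}$. The sum over $j\ge0$ is $O(\mu)$.
\end{proof}

\begin{lem}[Products]\label{l:prod}
The following hold.
\begin{enumerate}
\item Multiplication by $\gamma\in\mathcal M$ is bounded on $\A$, $\B$, and $\F$, and multiplication by $\gamma_x$ is bounded on $\A$, with norms at most $C\|\gamma\|_{\mathcal M}$. If $\gamma_\infty$ is constant, then $\|\ep f\nabla\gamma\|_\F\lesssim\|\gamma\|_{\mathcal M}\|f\|_\B$.
\item If $w=w(x)$ is bounded and $|w'|\lesssim\alpha^2$, then $\|wf\|_\A\lesssim\ell\|f\|_\A$.
\item $\|f_1f_2\|_\B\lesssim\mu\|f_1\|_\B\|f_2\|_\B$ and $\|f_1f_2\|_\F\lesssim\mu\|f_1\|_\B\|f_2\|_\F$.
\end{enumerate}
\end{lem}
\begin{proof}
Set $m_\gamma(x)=\int_\R|\gamma(x,\cdot)-\gamma(x',\cdot)|_\infty^2|x-x'|^{-2}dx'$. Then
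\[
[\gamma f]\le\|\gamma\|_{L^\infty}[f]+\|m_\gamma^{1/2}f\|.
\]
Hardy's inequality gives $m_\gamma\le4\|\gamma_x\|_{L^2L^\infty}^2$. If $\gamma$ is bounded and $|\gamma_x|\lesssim\alpha^2$, then splitting the integral at $|x-x'|=\jx/2$ gives $m_\gamma\lesssim\jx^{-1}$. If in addition $|\gamma-\gamma_\infty(s)|\lesssim\alpha$, the same splitting gives
\begin{equation}\label{mgamma}
m_\gamma\lesssim\jx^{-2}\le\alpha^2.
\end{equation}
The bound~\eqref{mgamma} applies to $\gamma$, $\gamma_x$, and $\ep\gamma_s$ when $\gamma\in\mathcal M$. With the Leibniz rule and~\eqref{classM}, it gives the first item. The bound $m_w\lesssim\jx^{-1}$ and the second item of Lemma~\ref{l:emb} give the second.

For the third item, note that $[f_1f_2]\le\|f_1\|_{L^\infty}[f_2]+\|f_2\|_{L^\infty}[f_1]$. By Hardy's bound for $m_{f_1}$ and Lemma~\ref{l:emb},
\[
[f_1f]\lesssim\mu\|f_1\|_\B\big([f]+\|f\|\big),\qquad\|f_1f\|+\|(f_1f)_x\|\lesssim\mu\|f_1\|_\B\big(\|f\|+\|f_x\|\big).
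\]
We apply these with $f=\pd_xf_2$ and $f=\pd_sf_2$, and again with the indices exchanged. This gives the estimate in $\B$. For the estimate in $\F$, we apply the second inequality with $f=f_2$, and we also use
\[
\ep\|f_2\,\pd_sf_1\|\le\ep\|\pd_sf_1\|_{L^\infty L^2}\|f_2\|_{L^2L^\infty}\lesssim\mu\|f_1\|_\B\|f_2\|_\F.\qedhere
\]
\end{proof}

\section{PDE tools}

\begin{lem}[Korn's inequality and a right inverse of the divergence]\label{l:pde}
The following hold.
\begin{enumerate}
\item Suppose that $h|_{s=0}=0$, $|\nabla h|\le C_0$, and $h_s\ge1/C_0$. Then for all $\zeta\in({}_0H^1)^2$,
\begin{equation}\label{korn}
\|\nabla\zeta\|^2\lesssim_{C_0,\lambda}\iint_S\mathsf C(\nabla\zeta,\nabla\zeta).
\end{equation}
\item There is a bounded linear map $\mathcal B:L^2(S)\to({}_0H^1)^2$ such that $(\theta,\Theta)=\mathcal Bf$ satisfies $\theta_s-\Theta_x=f$. It commutes with translations in $x$, and $\|\alpha^{-1}\nabla\mathcal Bf\|\lesssim\|\alpha^{-1}f\|$.
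\end{enumerate}
\end{lem}
\begin{proof}
Since $\lambda>0$, the quantity $\mathbb S\zeta:D\zeta$ controls the square of the symmetric part of $D\zeta$. The map $(x,s)\mapsto(x,h)$ is bi-Lipschitz, and the images of the unit cells of $S$ are uniformly Lipschitz domains. On each of them we apply Korn's inequality for fields vanishing on the bed, and then we sum. This proves the first item.

On the unit square, the divergence has a bounded right inverse with values in the $H^1$ fields that vanish on the bottom and on the two vertical sides. To see this, subtract a fixed field carrying the mean of $f$ through the top, and apply Bogovskii's operator~\cite[Section III.3]{Ga}. We use this right inverse on each cell $(a+j,a+j+1)\times(0,1)$, $j\in\mathbb Z$, and average over $a\in(0,1)$. The resulting operator commutes with translations. It enlarges supports by at most one unit in $x$, which gives the weighted bound.
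\end{proof}

\end{document}
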